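\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{exist}}
\newtheorem*{thmB}{Theorem \ref{splice}}
\newtheorem*{corC}{Corollary \ref{dichotomy}}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\newcommand\ExistThm{For $n\geq 3$ and $R>0$ there exists $\epsilon_1>0$ such that for every $\epsilon\in(0,\epsilon_1)$ there is a finite set $\cP$ of hyperbolic $n$--simplices for which $(\cP,\epsilon)$ is a Lego set for $R$.}

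\newcommand\SpliceThm{Let $n\geq4$, let $R,\epsilon>0$, and let $\cP$ be a finite set of hyperbolic $n$--simplices. Suppose that the closed hyperbolic $n$--manifolds of injectivity radius greater than $R$ have $(\cP,\epsilon)$--models which have bounded mesh and form a uniformly hyperbolic family. Then there is a closed $(\cP,\epsilon)$--manifold whose fundamental group is not isomorphic to that of any closed hyperbolic $n$--manifold.}

\newcommand\DichotomyCor{Let $n\geq2$ and $R>0$.
\begin{enumerate}
\item There is an $n$--dimensional Lego set for $R$ with models of bounded distortion if and only if $n\leq3$.
\item If $n\geq4$, then for every compact set $\cC$ of hyperbolic $n$--simplices there is $\epsilon_0>0$, depending only on $\cC$, such that no Lego set $(\cP,\epsilon)$ for $R$ with $\cP\subset\cC$ and $\epsilon\leq\epsilon_0$ has models of bounded mesh.
\end{enumerate}}

\begin{document}

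\title[Thurston's Lego sets]{Thurston's Lego sets \\ in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer a question of Cooper by showing that Thurston's Lego sets exist in every dimension. That is, for $R>0$ and small $\epsilon>0$ there is a finite set of hyperbolic $n$--simplices whose gluings with cone angles within $\epsilon$ of $2\pi$ yield every closed hyperbolic $n$--manifold of injectivity radius greater than $R$, and yield no closed manifold that is not hyperbolic. We also show that the cone metrics can be kept uniformly bi-Lipschitz to the hyperbolic metrics if and only if $n\leq 3$. The obstruction in higher dimensions comes from a single closed hypersurface that embeds in closed hyperbolic $n$--manifolds with infinitely many different bending angles.
\end{abstract}
\maketitle

A closed hyperbolic manifold with a given lower bound on its injectivity radius has a geodesic triangulation by simplices drawn from a fixed compact set \cite{Breslin}. Rounding off the edge lengths leaves finitely many shapes, at the price of cone angles that differ slightly from $2\pi$. In dimension three nothing is lost by doing so. A closed $3$--manifold glued from the rounded shapes with small enough angle errors is aspherical and has word-hyperbolic fundamental group, so it is hyperbolic by geometrization. This reasoning fails in higher dimensions, where Gromov--Thurston \cite{GT} constructed closed manifolds with curvature arbitrarily close to $-1$ and no hyperbolic metric. Cooper \cite[Problem 5.9]{DHM} asked whether a finite set of pieces with the same properties nevertheless exists for $n\geq4$. We first make his terminology precise.

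\begin{dfn}\label{lego}
Let $\cP$ be a set of compact, non-degenerate hyperbolic $n$--simplices. A \textbf{$(\cP,\epsilon)$--manifold} is a connected PL $n$--manifold obtained from copies of members of $\cP$ by pairing their facets isometrically, so that the cone angle at each codimension-two face lies in $(2\pi-\epsilon,2\pi+\epsilon)$. A \textbf{model} of a closed hyperbolic manifold $M$ is a $(\cP,\epsilon)$--manifold together with a homeomorphism to $M$. The pair $(\cP,\epsilon)$ is a \textbf{(Thurston) Lego set} for $R>0$ if $\cP$ is finite, every closed $(\cP,\epsilon)$--manifold admits a hyperbolic metric, and every closed hyperbolic $n$--manifold of injectivity radius greater than $R$ has a model.
\end{dfn}

The Gromov--Thurston manifolds do not settle the question, since a well-chosen $\cP$ might be unable to build them. Our first main result answers it affirmatively.

\begin{thmA}\ExistThm\end{thmA}

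The main idea is to subdivide a triangulation of $M$ so finely that each of its triangles has room for a computation certifying that $M$ is hyperbolic. We record the computation in small perturbations of the edge lengths. Any closed manifold built from the resulting pieces contains such a certificate, and covers the manifold that the certificate describes. The simulation of Turing machines by tiles, and the use of aperiodic tiles, go back to Wang and Berger \cite{Berger}.

The closest earlier work concerns local models for triangulations. Cooper--Thurston \cite{CT} triangulated all closed orientable $3$--manifolds using five vertex links. Cooper--Mavrakis--Patel \cite{CMP} showed that a family of manifolds is defined by finitely many local triangulations exactly when it consists of the manifolds that immerse in one compact branched manifold, and they gave such a description of the Sol $3$--manifolds in \cite{CMPSol}. A Lego set imposes further constraints: the cone angles must be close to $2\pi$, and nothing prevents a piece from being glued to its own mirror image. We know of no earlier construction of a Lego set in any dimension $n\geq4$.

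The cone metrics produced by Theorem \ref{exist} need not resemble the hyperbolic metrics, unlike those obtained by rounding. Our second main result shows that this is unavoidable. The \textbf{distortion} of a model of $M$ is the bi-Lipschitz constant of its homeomorphism to $M$. Its \textbf{mesh} is the largest diameter of the image of a simplex, after lifting to $\HH^n$.

\begin{dfn}\label{uniform}
A family of closed $(\cP,\epsilon)$--manifolds is \textbf{uniformly hyperbolic} if there are constants $D,\delta$ and a function $c$ such that the universal cover $X$ of each member, with its cone metric, satisfies:
\begin{enumerate}
\item[(U1)] every vertex link has at most $D$ simplices;
\item[(U2)] $X$ is $\delta$--hyperbolic; and
\item[(U3)] every ball $B(x,r)$ is null-homotopic in $B(x,c(r))$.
\end{enumerate}
\end{dfn}

\begin{thmB}\SpliceThm\end{thmB}

We prove this by placing one closed hypersurface $S$ in infinitely many closed hyperbolic manifolds, bent through a different angle in each. Two of the models must agree near $S$, so they can be cut there and glued to each other. The resulting manifold is not hyperbolic. The closed manifolds are produced by the method of separating, cutting and doubling that Agol \cite{Agol}, Belolipetsky--Thomson \cite{BT} and Bergeron--Haglund--Wise \cite{BHW} used to obtain short geodesics. As in \cite{GT}, hyperbolicity is ruled out by combining a symmetry with Mostow rigidity. The essential point here is that $S$ stays fixed while the angle varies.

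In Section \ref{fixed} we show that uniform hyperbolicity is automatic when the pieces lie in a fixed compact set and $\epsilon$ is small. Combining this with Theorem \ref{splice} gives:

\begin{corC}\DichotomyCor\end{corC}

We do not know whether the bound on the mesh can be dropped from part (2). It is used to ensure that the orbit maps of $\pi_1S$ into the universal covers of the models are uniformly proper.

\section{Geometric Background}

This section collects the known results that we use, together with two lemmas of a standard kind. Hyperbolic manifolds are connected unless we say otherwise, and need not be orientable.

\subsection{Gluings of Simplices}\label{gluings}
Simplices are compact and non-degenerate, and sets of simplices are topologized by edge lengths. A gluing need not be a simplicial complex, but as usual no face may be identified with itself by a non-identity map.

Suppose that a PL manifold of dimension at least two is glued from a compact set of hyperbolic (resp.\ spherical) simplices and that all cone angles equal $2\pi$. Then it is a complete hyperbolic (resp.\ spherical) manifold. Indeed, by induction on dimension, each link of dimension at least two is a simply connected closed spherical manifold and hence a round sphere; compare \cite[Ch.~11]{Ratcliffe}.

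\begin{thm}[Breslin \cite{Breslin}]\label{thick}
For $n\geq2$ and $R>0$ there is a compact set of hyperbolic $n$--simplices such that every closed hyperbolic $n$--manifold of injectivity radius greater than $R$ has a geodesic triangulation by members of this set.
\end{thm}

After two barycentric subdivisions we may assume that these triangulations are flag simplicial complexes. Their vertex degrees are bounded in terms of $n$ and $R$, since their solid angles are bounded below.

\subsection{Separability}\label{separability}
Quasiconvex subgroups of a word-hyperbolic, virtually compact special group are separable and are themselves virtually compact special \cite{HW,Wise}. Cocompact arithmetic hyperbolic lattices of simplest type are virtually compact special \cite{BHW}. So is every word-hyperbolic group that splits as a finite graph of groups with quasiconvex edge groups and virtually compact special vertex groups \cite[Thm 13.3]{Wise}. We use separability in Scott's form \cite{Scott}: if $H<\pi_1M$ is separable, then any compact subset of the cover corresponding to $H$ embeds in an intermediate cover of finite degree over $M$.

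\subsection{Books}
A \textbf{book} is a compact connected space $Z$ built from compact hyperbolic $(n-1)$--manifolds with non-empty totally geodesic boundary, the \textbf{pages}, by identifying each boundary component isometrically with one of a collection of closed $(n-2)$--manifolds, the \textbf{bindings}. It has \textbf{width} at least $w$ if distinct boundary components of the universal cover of any page are at least $w$ apart. A map from $Z$ to a hyperbolic $n$--manifold is \textbf{admissible} if it is a totally geodesic isometric immersion on each page, and any two ends of pages at the same binding make an angle of at least $\pi/4$.

\begin{lemma}\label{book}
There is a constant $w_0$ such that for any admissible map of a book $Z$ of width at least $w_0$, the lift $f\colon\widetilde Z\to\HH^n$ satisfies $d(f(x),f(y))\geq d(x,y)/3$. In particular $\pi_1Z$ injects with convex cocompact image, and $Z$ embeds in $\HH^n/\pi_1Z$.
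\end{lemma}

\begin{proof}
A geodesic of $\widetilde Z$ of length $\ell$ maps to a piecewise geodesic, with $k$ corners say. All segments but the first and last have length at least $w_0$. At a corner, the incoming and outgoing unit vectors have the same component $a$ along the binding. If the two pages make an angle $\phi$, then the angle at the corner has cosine $-|a|^2+(1-|a|^2)\cos\phi\leq\cos\phi$. So it is at least $\pi/4$.

If $k\leq1$, the endpoints are at least $\ell\sin(\pi/8)\geq\ell/3$ apart by comparison with the Euclidean plane. If $k\geq2$, then $\ell\geq kw_0/2$. For $w_0$ large, the usual estimate for broken geodesics with long segments puts the endpoints at least $\ell-Ck$ apart, where $C$ is universal. It suffices to require also that $w_0\geq3C$.
\end{proof}

\subsection{Actions on Hyperbolic Spaces}
We need the following form of the Bestvina--Paulin compactness theorem.

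\begin{lemma}\label{compactness}
Let $Q$ be the fundamental group of a closed hyperbolic manifold of dimension $m\geq3$, with a finite generating set $A$. Let $Q$ act isometrically on $\delta$--hyperbolic geodesic spaces $X_j$. Suppose that for each $r$ the number of $g\in Q$ with $d(x,gx)\leq r$ is bounded independently of $j$ and of $x\in X_j$. Then there are points $x_j\in X_j$ for which $\max_{a\in A}d(x_j,ax_j)$ is bounded.
\end{lemma}

\begin{proof}
Otherwise, rescaling by the minimal displacement of $A$ and passing to a limit gives an action of $Q$ on an $\R$--tree with no global fixed point \cite{Bestvina,Paulin}. For large $j$, a commutator of two elements fixing an arc moves the midpoint of an approximating segment in $X_j$ by at most a fixed multiple of $\delta$. An arc stabilizer therefore contains only finitely many commutators. It thus has no non-abelian free subgroup, and is cyclic. By \cite[Thm 9.5]{BF}, $Q$ splits non-trivially over a cyclic, possibly trivial, subgroup $C$. The vertex groups have infinite index, so their $m$th homology vanishes. The Mayer--Vietoris sequence then embeds $H_m(Q;\Z/2)\neq0$ in $H_{m-1}(C;\Z/2)=0$, a contradiction.
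\end{proof}

\section{Lego sets from tilings}

In this section we fix $n$ and $R$ and prove the following.

\begin{thm}\label{exist}\ExistThm\end{thm}

In Subsection \ref{labels} we give local rules on labeled triangulations that force hyperbolicity. In \ref{lengths} we choose edge lengths for which folding can be detected from cone angles. We combine the two in \ref{pieces}.

\subsection{}\label{labels}
Let $\cB$ be the collection of flag triangulations supplied by Theorem \ref{thick}. Their degrees are bounded, so there is a number $\kappa$ such that the vertices of each can be colored by $\{1,\dots,\kappa\}$, injectively on every closed vertex star. Fix such colorings. Let $\cT$ be the set of all finite flag complexes, with vertices numbered $1,2,\dots$ and colored in this way, that are isomorphic to a geodesic triangulation of a closed hyperbolic $n$--manifold. After numbering vertices we regard $\cB$ as a subset of $\cT$.

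\begin{lemma}\label{re}
The set $\cT$ is recursively enumerable.
\end{lemma}

\begin{proof}
By Subsection \ref{gluings}, a colored flag complex lies in $\cT$ if and only if it is a closed connected PL $n$--manifold and its edges can be given lengths making all simplices hyperbolic and all cone angles $2\pi$. If the first condition holds, this can be confirmed by searching for Pachner moves that take each vertex link to the boundary of a simplex \cite{Pachner}. The second condition is semialgebraic in the hyperbolic cosines of the lengths, so it is decidable \cite{Tarski}.
\end{proof}

For $K\in\cT$ and an integer $L\geq1$, identify each simplex of $K$ having color set $J$ with
\[ \Delta_J(L)=\Big\{x\in\R^J : x_j\geq0,\ \sum_j x_j=L\Big\}\subset\R^\kappa. \]
Cut it along the hyperplanes on which a sum $x_p+x_{p+1}+\dots+x_q$ of consecutive coordinates is an integer. This gives the \textbf{edgewise subdivision} $K_L$ of $K$ \cite{EG}. Its vertices are the integer points, and its simplices fall into finitely many translation classes independent of $L$. Adjacent vertices differ by a vector with entries in $\{-1,0,1\}$. Two vertices of $\Delta_J(L)$ that differ by $e_i-e_j$ are adjacent, and each corner of $\Delta_J(L)$ lies in exactly one top-dimensional simplex of its subdivision.

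We now write data on the edges and triangles of $K$. Fix a binary encoding of triples $(K,a,b)$, where $a$ and $b$ are vertices of $K$. Along an edge $ab$ with colors $i<j$, write the code of $(K,a,b)$ followed by blanks, putting the letter with index $x_j\in\{0,\dots,L\}$ at the vertex $x$. The \textbf{content} of a word is the part before its first blank.

By Lemma \ref{re}, for each triple of colors $i<j<k$ there is a deterministic Turing machine $T_{ijk}$ with the following behavior. It has one tape, with cells $0,1,2,\dots$ and three input tracks. It accepts exactly when the contents of the tracks are the codes of $(K,a,b)$, $(K,b,c)$ and $(K,a,c)$, for some $K\in\cT$ and some triangle $abc$ of $K$ with colors $i,j,k$. It enters its accepting state only with its head at cell $0$, and then stays there.

Let $abc$ be a triangle of $K$ with colors $i<j<k$, and let $\alpha,\beta,\gamma$ be the words on $ab,bc,ac$. Use $u=x_j$ and $v=x_k$ as coordinates on the triangle. At the vertex $(u,v)$ write
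\[ \big(\beta(v),\ \beta(u+v),\ \gamma(u+v),\ T(u,v)\big), \]
where $T(u,v)$ is the symbol in cell $u$ at time $v$ when $T_{ijk}$ runs on $(\alpha,\beta,\gamma)$, together with the state if the head is there. Take $L$ larger than all code lengths and running times for $K$. The quadruples then obey these rules:
\begin{enumerate}
\item[(R1)] The first entry is unchanged by the step $e_j-e_i$, and the second and third by the step $e_j-e_k$.
\item[(R2)] Where $x_i=0$, the first entry is the letter on $bc$. Where $x_j=0$, the first two entries agree and the third is the letter on $ac$.
\item[(R3)] Where $x_k=0$, the tracks of the fourth entry are the letter on $ab$ and the second and third entries. The head is present there, in its initial state, exactly when also $x_j=0$.
\item[(R4)] The fourth entry at $(u,v+1)$ follows by the transition rule of $T_{ijk}$ from those at $(u,v)$, $(u+1,v)$ and, if $u>0$, $(u-1,v)$. At $(0,L)$ it shows the accepting state.
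\end{enumerate}
Each instance of a rule involves the star of a single vertex. Conversely, suppose that arbitrary words on the sides of a subdivided triangle extend to quadruples obeying the rules. Then (R1)--(R3) place the three words on the row $v=0$. By (R4), the machine $T_{ijk}$ accepts these words, continued by blanks.

Finally, fix an aperiodic set of Wang tiles \cite{Berger} and a tiling $\omega$ of $\Z^2$ by it. Thus no tiling by this set is invariant under a finite-index subgroup of $\Z^2$. We label each vertex $x$ of $K_L$ with:
\begin{itemize}
\item its support $\{j:x_j\neq0\}$ and its residue $x \bmod 3$;
\item the tile $\omega(x_i,x_j)$, if the support has $n+1$ elements, where $i<j$ are the two smallest; and
\item for each edge or triangle of $K$ containing $x$, its color set and the letter or quadruple that it carries at $x$.
\end{itemize}
The labels lie in a finite set independent of $K$ and $L$. We call the labeled complex $K_L$ a \textbf{decorated triangulation}.

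\begin{prop}\label{rules}
Let $N$ be a finite connected simplicial complex with labeled vertices. Suppose that each closed vertex star of $N$ is isomorphic, respecting centers and labels, to a vertex star of some decorated triangulation. Then $N$ covers a member of $\cT$.
\end{prop}

\begin{proof}
The hypothesis makes $N$ a closed PL $n$--manifold. Define the support of a simplex to be the union of the supports of its vertices. For an $n$--simplex it has $n+1$ elements, and for a facet it has $n$ or $n+1$. Glue the $n$--simplices of $N$ only along the facets of the latter kind, and call the resulting components \textit{blocks}. All $n$--simplices of a block $C$ have the same support $J$. We claim that $C$ is the edgewise subdivision of some $\Delta_J(L)$.

The residues modulo $3$ assign to each oriented edge a vector with entries in $\{-1,0,1\}$. This identifies each simplex of $C$, up to translation, with a simplex of $A_J=\{x\in\R^J:\sum x_j=0\}$. By hypothesis each vertex star of $C$ is then a translate of a vertex star in a subdivided $\Delta_J(L')$. So $C$ is a compact flat manifold with locally convex boundary and with translations for holonomy. Its universal cover develops isometrically onto a closed convex set $\Omega\subset A_J$. From the local form of the boundary,
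\[ \Omega=\{x\in A_J: x_j\geq a_j \text{ for } j\in I\} \]
for some $I\subset J$ and constants $a_j$. The group $\pi_1C$ acts cocompactly on $\Omega$ by translations.

Suppose $I=\emptyset$. Then every vertex of $\Omega$ carries a tile. Let $i<j$ be the two smallest elements of $J$. The tile is unchanged by steps $e_p-e_q$ with $p,q\notin\{i,j\}$, so it depends only on $(x_i,x_j)$. The steps $e_i-e_p$ and $e_j-e_p$ show that these tiles form a tiling of $\Z^2$. It is invariant under the projection of $\pi_1C$, which has finite index, contradicting aperiodicity. If $\emptyset\neq I\neq J$, then for $j\in I$ the function $x_j$ is $\pi_1C$--invariant and unbounded on $\Omega$, contradicting compactness. Hence $I=J$, so $\Omega$ is a simplex and $\pi_1C$ is trivial. This proves the claim. The local models also show that the support labels in $C$ are the actual supports in $\Delta_J(L)$.

Consider two adjacent facets of $N$ lying in one facet of $C$. Inspecting the star of a common vertex shows that they are also adjacent in a facet of the block on the other side. Each facet of a block is therefore glued by a single translation onto a facet of another block. So all blocks have the same $L$, and they are the $n$--simplices of a complex $N_0$ that $N$ subdivides. The vertices of $N_0$ are colored by their supports. The blocks at such a vertex correspond to the $n$--simplices of $N$ there, so they are arranged, with their color sets, as in a vertex star of a member of $\cT$. Thus $N_0$ is a simplicial complex whose coloring is injective on closed vertex stars.

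Every edge of $N_0$ carries a word, and every triangle carries quadruples obeying (R1)--(R4). Hence the contents of the words around any triangle are the codes of $(K,a,b)$, $(K,b,c)$ and $(K,a,c)$, for a triangle $abc$ with the same colors in some $K\in\cT$. An edge of $N_0$ thus specifies a complex $K$, and a vertex of $K$ for each of its ends. Two edges of a triangle specify the same complex, and the same vertex at their common end. Since $N_0$ and its vertex links are connected, we obtain a single $K\in\cT$ and a color-preserving map from the vertices of $N_0$ to those of $K$ that takes edges to edges.

This map is simplicial because $K$ is flag. It is injective on closed vertex stars because it preserves colors. By invariance of domain it is a local homeomorphism of closed manifolds, and hence a covering.
\end{proof}

\subsection{}\label{lengths}
If several dihedral angles at a codimension-two face add up to $\pi$, then the corresponding pieces and their mirror images close up around that face. The next lemma excludes this with a uniform margin.

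\begin{lemma}\label{generic}
There are $\mu>0$ and a compact set $\cE$ of Euclidean $n$--simplices, depending only on $n$ and $R$, with the following property. For $K\in\cB$, $\epsilon>0$ and all sufficiently large $L$, the edges of $K_L$ can be given lengths so that every $n$--simplex lies in $\cE$ and the dihedral angles $\alpha_1,\dots,\alpha_r$ at each codimension-two face satisfy
\begin{equation}\label{angles}
\Big|\sum\alpha_i-2\pi\Big|<\frac{\epsilon}{2}\qquad\text{and}\qquad\Big|\sum m_i\alpha_i-\pi\Big|\geq\mu\quad\text{for all integers } m_i\geq0.
\end{equation}
\end{lemma}

\begin{proof}
Let $M$ be the manifold that $K$ triangulates. If a simplex of $K$ has vertices $v_j$ in the hyperboloid model, send $x\in\Delta_J(L)$ to the normalization of $\sum x_jv_j$. This realizes $K_L$ as a geodesic triangulation of $M$. Multiply all distances in $M$ by $L$. The simplices of $K$ lie in a compact set, so those of $K_L$ are now uniformly bi-Lipschitz to a unit Euclidean simplex.

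View the star of a codimension-two face in a Klein model centered at one of its vertices and scaled by $L$. It is a cycle of Euclidean simplices going once around that face. These configurations lie in a compact family $\cS$ independent of $K$ and $L$, and the metric on them tends uniformly to the Euclidean one as $L\to\infty$. Choose $s>0$ so that the simplices in members of $\cS$ stay uniformly non-degenerate when each vertex moves by at most $2s$. The dihedral angles are then bounded below, so only finitely many tuples $(m_i)$ are relevant.

For each member of $\cS$ and each tuple, $g=\sum m_i\alpha_i-\pi$ is a real analytic function of the displacements of the vertices. It is not identically zero. Indeed, if the $m_i$ are all equal then $g$ is an odd multiple of $\pi$. Otherwise $m_i\neq m_{i+1}$ for some $i$, and $g$ changes when the facet between the $i$th and $(i+1)$st simplices is rotated about the codimension-two face. So the measure of $\{|g|\leq2\mu\}$ tends to zero with $\mu$. This measure is upper semicontinuous on the compact set $\cS$, so the convergence is uniform.

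Now move the vertices of $K_L$ independently to uniformly random points of their $s$--balls in $M$. Give each edge the new distance between its ends. For large $L$, these lengths define Euclidean simplices in a fixed compact set $\cE$, and the first inequality of \eqref{angles} always holds. The event that the second fails at a given face is independent of all but at most $d$ other such events, where $d$ depends only on $n$ and $R$. By the previous paragraph we may fix $\mu$ so that for large $L$ each event has probability less than $1/(e(d+1))$. By the Lov\'asz local lemma \cite[Ch.~5]{AS}, some choice avoids all of them.
\end{proof}

\subsection{}\label{pieces}
It remains to record the labels in the shapes of the pieces.

\begin{proof}[Proof of Theorem \ref{exist}]
Let $\alpha_0$ be the least dihedral angle of a member of $\cE$, put $\epsilon_1=\min\{1,\mu,\alpha_0\}$, and fix $\epsilon<\epsilon_1$. For each $K\in\cB$ choose a decorated triangulation $K_L$ with edge lengths as in Lemma \ref{generic}. By compactness there are $\eta,\lambda>0$ with the following property. If the edge lengths of a member of $\cE$ are changed by at most $2\eta$ and then multiplied by $\lambda$, they define a hyperbolic simplex, and each dihedral angle changes by a factor within $\epsilon/100$ of $1$.

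The complexes $K_L$ have bounded degree. So we may give their vertices \textit{tags} from a fixed finite set, injectively on each closed vertex star. Mark each edge with its length, rounded to the nearest multiple of $\eta$. The \textit{type} of a vertex is the isomorphism class of its star, with its center, labels, tags and marks. The type of an edge is the unordered pair of types of its ends; it determines the mark. Only finitely many types occur. Assign to the edge types pairwise distinct numbers $\ell$, each within $\eta$ of the corresponding mark. Each $n$--simplex of each $K_L$ now determines a hyperbolic simplex with edge lengths $\lambda\ell$. Let $\cP$ be the finite set of these simplices.

By \eqref{angles}, each $K_L$ becomes a $(\cP,\epsilon)$--manifold. So every closed hyperbolic $n$--manifold of injectivity radius greater than $R$ has a model.

Now let $N$ be any closed $(\cP,\epsilon)$--manifold. The length of an edge of a piece determines its type. The three edge types of a triangle determine its vertex types, because these are distinct. As $n\geq3$, the gluings preserve vertex types. Let $v$ be a vertex of $N$, and let $\mathrm{St}$ be a star of the same type in one of the chosen $K_L$. Each $n$--simplex at $v$ has a unique tag-preserving isomorphism to an $n$--simplex of $\mathrm{St}$, and this preserves labels and marks. We claim that these maps identify the star of $v$ with $\mathrm{St}$.

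Let $f$ be a codimension-two face containing $v$. Its link maps to a closed edge path in the corresponding link in $\mathrm{St}$. That link is a circle, whose edges have Euclidean angles $\alpha_1,\dots,\alpha_r$ satisfying \eqref{angles}. Suppose the path crosses the $i$th edge $M_i$ times. All $M_i$ have the same parity. The cone angle of $N$ at $f$ is within $\epsilon$ of $2\pi$, so by the choice of $\eta$ and $\lambda$,
\[ \Big|\sum M_i\alpha_i-2\pi\Big|<1.1\,\epsilon. \]
If the $M_i$ were even, the left side would be at least $2\mu$. If they were odd and not all equal to $1$, it would be at least $2\alpha_0-\epsilon/2$. Both are impossible, so all $M_i=1$ and the link of $f$ maps homeomorphically.

We continue by induction on the codimension of a face containing $v$. In codimension at least three, its link is compact and connected and maps by a local homeomorphism to a simply connected sphere. So this map is a homeomorphism too, which proves the claim. Since tags are distinct on stars, $N$ is a simplicial complex. Proposition \ref{rules} now shows that $N$ covers a closed hyperbolic manifold, so it is hyperbolic.
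\end{proof}

\section{Splicing along bent hypersurfaces}

Throughout this section $n\geq4$ and $R>0$ are fixed. In \ref{bent} we construct closed hyperbolic manifolds containing a fixed hypersurface, bent in the sense of Johnson--Millson \cite{JM} through varying angles. In \ref{cross} we show that gluing two of them to each other destroys hyperbolicity. In \ref{match} we carry out this gluing with the pieces of $\cP$.

\subsection{}\label{bent}
Fix $w>\max\{w_0,6R\}$, with $w_0$ as in Lemma \ref{book}. Realize $\HH^n$ using the quadratic form $q=-\sqrt2\,x_0^2+x_1^2+\dots+x_n^2$, whose Galois conjugate is positive definite. For $t\in\Q\cap(0,1)$ put
\[ \widetilde\Sigma=\{x_n=0\},\qquad \widetilde H_t=\{x_{n-1}=tx_n\},\qquad \widetilde\Lambda=\{x_{n-1}=x_n=0\}. \]
The hyperplanes $\widetilde\Sigma$ and $\widetilde H_t$ meet along $\widetilde\Lambda$ at angles $\pi/2\pm\theta_t$, where $\theta_t=\arctan t<\pi/4$.

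Let $\Gamma$ be the principal congruence subgroup of $\mathrm{SO}^+(q,\Z[\sqrt2])$ of level $m$, where $m$ is a large power of $3$. Then $\HH^n/\Gamma$ is a closed manifold of injectivity radius greater than $R$. The stabilizer in $\Gamma$ of each of the three subspaces acts cocompactly on it. It acts trivially on the normal space, since it acts there through a finite group congruent to the identity modulo $3$. Let $\Sigma$ and $\Lambda$ be the quotients of $\widetilde\Sigma$ and $\widetilde\Lambda$ by their stabilizers. Note that $\pi_1\Lambda$ stabilizes every $\widetilde H_t$.

For $m$ large, $\Lambda$ is a two-sided embedded hypersurface of $\Sigma$ whose distinct lifts to $\widetilde\Sigma$ are at least $w$ apart. Indeed, for $\gamma\in\pi_1\Sigma$ the number $a=\langle\gamma e_{n-1},e_{n-1}\rangle$ is congruent to $1$ modulo $m$, and its conjugate has absolute value at most $1$. So either $a=1$ and $\gamma e_{n-1}=e_{n-1}$, or $|a-1|\geq m^2/2$.

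Let $F$ be a component of $\Sigma$ cut along $\Lambda$, and let $S$ be the double of $F$. This is a closed hyperbolic $(n-1)$--manifold that does not depend on $t$. We write $Q=\pi_1S$. We call the side $x_n>0$ of $F$ \textit{positive}.

\begin{lemma}\label{collar}
Let $H$ be the quotient of $\widetilde H_t$ by a finite-index subgroup of its stabilizer in $\Gamma$ that contains $\pi_1\Lambda$. For any $w'>0$ there is a finite cover $H'$ of $H$ to which $\Lambda$ lifts as an embedded hypersurface, such that distinct lifts of $\Lambda\subset H'$ to $\widetilde H_t$ are at least $w'$ apart, and such that the reflection of $\widetilde H_t$ in $\widetilde\Lambda$ descends to $H'$.
\end{lemma}

\begin{proof}
By separability, the closed $w'$--neighborhood of $\Lambda$ in $\widetilde H_t/\pi_1\Lambda$ embeds in a finite cover of $H$. The reflection is defined over $\Q(\sqrt2)$, so it commensurates the group of this cover. It also centralizes $\pi_1\Lambda$. Intersect the group with its conjugate by the reflection.
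\end{proof}

\begin{lemma}\label{double}
For each $t$ there is a compact hyperbolic $n$--manifold $Y_t$ with totally geodesic boundary that contains $F$ as a properly embedded totally geodesic hypersurface, such that:
\begin{itemize}
\item along each component of $\partial F$, the angles between $F$ and $\partial Y_t$ are $\pi/2\mp\sigma\theta_t$ on the positive and negative sides, respectively, where $\sigma=\pm1$ does not depend on $t$; and
\item the double $M_t$ of $Y_t$ has injectivity radius greater than $R$, and $\pi_1M_t$ is virtually compact special.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H_t$ be given by Lemma \ref{collar} with $w'=w$. Then $Z=\Sigma\cup_\Lambda H_t$ is a book of width at least $w$, and its map to $\HH^n/\Gamma$ is admissible. Distinct lifts of $H_t$ are at least $w$ apart in $\widetilde Z$, so by Lemma \ref{book} they are more than $2R$ apart in $\HH^n$. By separability, the closed $2R$--neighborhood of $Z$ in $\HH^n/\pi_1Z$ embeds in a finite cover of $\HH^n/\Gamma$. Cut this cover along $H_t$, and let $Y_t$ be the component containing $F$. The angles are as stated.

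A closed geodesic of $M_t$ either lies in one copy of $Y_t$, or contains an arc that crosses the interior of a copy from boundary to boundary. In both cases it is longer than $2R$. Finally, $\pi_1M_t$ splits over quasiconvex subgroups with two vertex groups $\pi_1Y_t$, and $\pi_1Y_t$ is quasiconvex in $\Gamma$. So the last assertion follows from Subsection \ref{separability}.
\end{proof}

Doubling $F$ embeds $S$ in $M_t$ as a two-sided admissible book of width at least $w$, with angles $\pi\pm2\theta_t$ along $\partial F$. So $Q$ is a convex cocompact subgroup of $\pi_1M_t$. Let $W_t=\HH^n/Q$ be the corresponding cover. The reflection $\rho$ of $M_t$ preserves $S$ and each of its sides.

\begin{dfn}\label{symmetric}
A finite cover $M$ of $M_t$ with $Q<\pi_1M$ is \textbf{symmetric} if $\rho$ lifts to an involution of $M$ that preserves $S$ and has the following property. Each component $H'$ of its fixed set that meets $S$ does so in a single component $\Lambda$ of $\partial F$; the components of $H'$ cut along $\Lambda$ have width at least $w_0$; and $H'$ has an isometric involution that fixes $\Lambda$ pointwise and exchanges its sides.
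\end{dfn}

\begin{lemma}\label{cover}
For every $t$ and $r$, the closed $r$--neighborhood of $S$ in $W_t$ embeds in a symmetric cover of $M_t$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{collar} to $H_t$ with $w'>\max\{w_0,6r\}$. Attach a copy of the resulting $H'$ to $S$ along each component of $\partial F$. This gives a book $Z'$ of width at least $w_0$ with an admissible map to $M_t$. Distinct lifts of $S$ are at least $w'$ apart in $\widetilde{Z'}$, and so more than $2r$ apart in $\HH^n$. Hence the $r$--neighborhood of $S$ in $W_t$ embeds in $\HH^n/\pi_1Z'$. By separability, its union with $Z'$ embeds in a finite cover $\HH^n/G$ of $M_t$.

The reflection $\rho$ acts on $Z'$, exchanging the two copies of $F$ and fixing the copies of $H'$. So a lift $\tilde\rho$ fixing a base point on $\partial F$ normalizes $\pi_1Z'$. The cover with group $G\cap\tilde\rho G\tilde\rho$ is symmetric: the fixed components that meet $S$ are the embedded copies of $H'$.
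\end{proof}

\subsection{}\label{cross}
Let $M$ and $M'$ be symmetric covers of $M_s$ and $M_t$. Cut both along $S$, and glue the positive side of each to the negative side of the other by the identity of $S$. We call the resulting closed manifold, which may be disconnected, their \textbf{splice}.

\begin{prop}\label{nonhyp}
If $s\neq t$, then some component of the splice $N_0$ has fundamental group not isomorphic to that of a closed hyperbolic $n$--manifold.
\end{prop}

\begin{proof}
The involutions of $M$ and $M'$ agree on $S$ and preserve its sides. So they define an involution $\rho$ of $N_0$, which preserves each component. The quotient $Y=N_0/\rho$ is obtained from two hyperbolic manifolds with totally geodesic boundary by cutting along $F$ and regluing. It is thus a compact hyperbolic manifold, possibly disconnected, whose boundary is totally geodesic away from two copies of $\partial F$. By Lemma \ref{double}, the interior angles along the two copies of any component of $\partial F$ are $\pi+\theta$ and $\pi-\theta$, where $\theta=\theta_s-\theta_t\neq0$.

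The involutions of the hypersurfaces $H'$ in Definition \ref{symmetric} combine to give an intrinsic isometry $\tau$ of $\partial Y$, which we take to be the identity on the remaining components. It exchanges the two copies of each component of $\partial F$ by the identity map. In $V=Y\cup_\tau Y$ the angles therefore add up to $2\pi$, and $V$ is a closed hyperbolic manifold. Each component $B$ of $\partial Y$ is either totally geodesic in $V$ or an admissible book of width at least $w_0$. So $B$ is aspherical and $\pi_1$--injective, and it follows that the components of $Y$ are aspherical too. If $B$ is bent then $\pi_1B$ preserves no hyperplane of $\HH^n$, since the limit sets of two adjacent pages span different hyperplanes.

Suppose that the proposition is false. We claim that $(Y,\partial Y)$ is then homotopy equivalent to a pair $(Y^0,\partial Y^0)$, where $Y^0$ is a compact hyperbolic manifold with totally geodesic boundary.

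Fix a component $N_1$ of $N_0$, with image $Y_1$ in $Y$. Let $G$ be the group of all lifts of $\rho$ and of the identity to $\widetilde N_1$. The space $\widetilde N_1$ is a tree of copies of $\widetilde Y_1$ glued along boundary components, so it is contractible. From the action on this tree, each non-trivial finite subgroup of $G$ is generated by the reflection $r$ in one such boundary component $\widetilde B$. The fixed set of $r$ is the contractible set $\widetilde B$, and its centralizer is $\pi_1B\times\langle r\rangle$. In particular $\widetilde N_1$ is a classifying space for proper actions of $G$.

By Mostow rigidity, the assumed action of $\pi_1N_1$ on $\HH^n$ extends to a proper cocompact isometric action of $G$. The centralizer of $r$ acts cocompactly on the fixed subspace of $r$ in $\HH^n$, so this subspace is a hyperplane. Hence $\HH^n/G$ is a hyperbolic manifold with totally geodesic boundary. As $\HH^n$ is also a classifying space for proper actions, it is $G$--homotopy equivalent to $\widetilde N_1$ \cite{Luck}. Passing to quotients proves the claim.

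Since $n-1\geq3$, Mostow rigidity gives an isometry $\tau^0$ of $\partial Y^0$ that corresponds to $\tau$ up to homotopy. Then $Y^0\cup_{\tau^0}Y^0$ is a closed hyperbolic manifold. It is homotopy equivalent to $V$ by a map that takes $\partial Y^0$ to $\partial Y$. By Mostow rigidity once more, every $\pi_1B$ preserves a hyperplane in the universal cover of $V$. This is a contradiction.
\end{proof}

\subsection{}\label{match}
We can now prove our second main result.

\begin{thm}\label{splice}\SpliceThm\end{thm}

\begin{proof}
For $j\geq2$, use Lemma \ref{cover} with $t=1/j$ and $r=j$. To simplify notation, write $M_j$ for the resulting symmetric cover and $W_j$ for its cover with group $Q$. The injectivity radius of $M_j$ is greater than $R$. Identify $M_j$ with its given model, and let $X_j$ be its universal cover with the cone metric. Below, ``bounded'' means bounded independently of $j$. By (U1) and the finiteness of $\cP$, a bounded subset of $X_j$ meets a bounded number of simplices. As the mesh is bounded, such a subset also has bounded hyperbolic diameter.

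\textbf{Step 1:} \emph{A bounded subcomplex that separates $W_j$.}
By Lemma \ref{compactness} there are vertices $x_j\in X_j$ that a fixed finite generating set of $Q$ moves a bounded distance. Fix a triangulation of $S$. Map the vertices of $\widetilde S$ equivariantly to $Qx_j$ and extend over the skeleta using (U3). This gives a map $f_j\colon S\to W_j$, homotopic to the inclusion, whose image lies in a bounded ball about the image of $x_j$. Let $U_j$ be the union of the $n$--simplices of $W_j$ that meet a slightly larger ball. It is connected, it has a bounded number of simplices, and it contains $f_j(S)$ in its interior. In particular $\pi_1U_j\to Q$ is onto.

We next locate $x_j$ in the hyperbolic metric. Choose two generators of $Q$ that do not commute. They move $x_j$ a bounded distance and have translation length greater than $2R$, so $x_j$ lies a bounded distance from both of their axes. By Lemma \ref{book} the embeddings $\widetilde S\to\HH^n$ are uniformly bi-Lipschitz. So by the Morse lemma $x_j$ lies a bounded distance from a fixed point of $\widetilde S$, and the convex core of $W_j$ lies in a bounded neighborhood of $S$. It also follows that the elements of $Q$ represented by edge loops of bounded length at the base vertex lie in a finite set independent of $j$.

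After passing to a subsequence, we may therefore identify all the based complexes $U_j$ with one complex $U$, isometrically on simplices, so that the homomorphisms $\pi_1U\to Q$ coincide. Their kernel $K$ is normally generated by finitely many loops, since $Q$ is finitely presented. By (U3) there is a subcomplex $U_j'\subset W_j$ of bounded diameter that contains all simplices meeting $U$ and in which $K$ dies.

Let $I_j$ be the closed $r$--neighborhood of the convex core of $W_j$. We fix $r$ so that the interior of $I_j$ contains $S$ and $U'_j$ for all $j$. For large $j$ the set $I_j$ embeds in $M_j$. The closure of its complement in $W_j$ is homeomorphic to $\partial I_j\times[0,\infty)$.

Since $S$ is two-sided and carries $\pi_1W_j$, it divides $W_j$ into halves $W_j^+$ and $W_j^-$. The geodesic homotopy from $f_j$ to the inclusion stays in the interior of $I_j$. So by mod $2$ intersection numbers, every path from $W_j^+-\operatorname{int}I_j$ to $W_j^--\operatorname{int}I_j$ meets $f_j(S)$. The union of the $n$--simplices not in $U$ is therefore a disjoint union $C_j^+\sqcup C_j^-$ of subcomplexes, where $C_j^\pm$ contains $W_j^\pm-\operatorname{int}I_j$.

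\textbf{Step 2:} \emph{Regluing.}
By the pigeonhole principle there are large $i\neq j$ for which the identity of $U$ extends to an isomorphism $U_i'\to U_j'$ that is isometric on simplices and takes $U_i'\cap C_i^\pm$ to $U_j'\cap C_j^\pm$. In $M_i\sqcup M_j$, undo the facet pairings between $U$ and $C_i^+$ and between $U$ and $C_j^+$. Then attach the facets on the positive side to the copy of $U$ in the other manifold. Call the result $N$. Equivalently, put
\[ J=C_i^-\cup U\cup C_j^+\qquad\text{and}\qquad J^*=C_j^-\cup U\cup C_i^+. \]
Then $N$ is obtained by replacing $I_i\sqcup I_j$ with $J\sqcup J^*$, truncated along $\partial I_i\sqcup\partial I_j$. Since $U\cap C^+$ and $U\cap C^-$ are disjoint, the link of each face of $N$ is isometric to a link in $M_i$ or $M_j$. So the components of $N$ are closed $(\cP,\epsilon)$--manifolds.

\textbf{Step 3:} \emph{The fundamental group.}
For $k\in\{i,j\}$ let $G_k^\pm$ be the quotient of $\pi_1(U\cup C_k^\pm)$ by the normal closure of $K$. The composition
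\[ Q=\pi_1U/K\longrightarrow G_k^\pm\longrightarrow\pi_1W_k=Q \]
is the identity, so the first map is injective. By van Kampen's theorem, $\pi_1W_k$ is the amalgam $G_k^-*_QG_k^+$. The factors of an amalgam embed in it, so $G_k^\pm=Q$. Now $J$ contains a copy of $U_i'$, so $K$ dies in $\pi_1J$. Hence
\[ \pi_1J=G_i^-*_QG_j^+=Q, \]
and in the same way $\pi_1J^*=Q$.

Let $p_k\colon W_k\to S$ be a homotopy inverse to the inclusion. We have shown that there is a map $J\to S$ that induces an isomorphism on $\pi_1$ and is homotopic to $p_i$ on $C_i^-$ and to $p_j$ on $C_j^+$. The same is true of $W_i^-\cup_SW_j^+$ and its two halves. Corresponding statements hold for $J^*$ and $W_j^-\cup_SW_i^+$.

Remove the interiors of $I_i$ and $I_j$ from $M_i\sqcup M_j$, and attach two copies of $S$ by the mapping cylinders of the restrictions of these maps to $\partial I_i\sqcup\partial I_j$. By van Kampen's theorem, the components of this space have the same fundamental groups as those of $N$, and also as those of the splice of $M_i$ and $M_j$. The theorem now follows from Proposition \ref{nonhyp}.
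\end{proof}

\section{Pieces of fixed size}\label{fixed}

We finally consider pieces drawn from a compact set that is chosen before $\epsilon$, as they are when one rounds off a geodesic triangulation.

\begin{prop}\label{small}
For every compact set $\cC$ of hyperbolic $n$--simplices, $n\geq2$, there is $\epsilon_0>0$ such that the closed $(\cC,\epsilon_0)$--manifolds form a uniformly hyperbolic family.
\end{prop}

\begin{proof}
For (U1) we bound the size of $m$--dimensional links, for small $\epsilon$, by induction on $m$. The case $m=1$ holds because dihedral angles are bounded below. Suppose that $m\geq2$ and that there are $m$--dimensional links of unbounded size as $\epsilon\to0$. Their own links have bounded size. So after choosing base points, a subsequence converges, combinatorially and in its edge lengths, to an infinite connected PL manifold. This is glued from a compact set of spherical simplices with cone angles $2\pi$. By Subsection \ref{gluings} it is a complete spherical manifold of infinite volume, which is impossible.

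From now on we pass to second barycentric subdivisions and measure length and area combinatorially. This changes distances by a bounded factor. By (U1), any sequence of based $(\cC,\epsilon_i)$--manifolds with $\epsilon_i\to0$ has a subsequence converging in the same sense to a complete hyperbolic manifold triangulated by members of $\cC$. There is also a constant $C$ such that in every triangulation of $\HH^n$ by members of $\cC$, edge loops of length $\ell$ have area at most $C\ell$, and $B(x,r)$ is null-homotopic in $B(x,Cr)$ for $r\geq1$.

For (U2) we use Gromov's local-to-global principle \cite{Gromov}, in the form proved in \cite{BHK}. It gives constants $A$ and $C'$, depending only on $C$, with the following property. If every edge loop of area at most $A$ in a finite simplicial complex has area at most $C$ times its length, then every null-homotopic edge loop has area at most $C'$ times its length. Suppose the hypothesis fails along a sequence with $\epsilon_i\to0$. The offending loops and their filling discs have bounded size, so after passing to a subsequence they appear in a limit. There the loop lifts to $\HH^n$ and bounds a disc of area at most $C$ times its length. This disc appears in all late terms of the sequence, a contradiction. So for small $\epsilon$ the universal covers $X$ satisfy a uniform linear isoperimetric inequality, and (U2) follows.

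This inequality also shows that limits of the spaces $X$ as $\epsilon\to0$ are simply connected, and hence equal to $\HH^n$. Thus for any fixed $r_0$ and all small enough $\epsilon$, each ball $B(x,r)$ in $X$ with $1\leq r\leq r_0$ is null-homotopic in $B(x,Cr+1)$.

Let $P_d$ be the Rips complex on the vertices of $X$. For a suitable $d=d(\delta)\geq1$, the subcomplex of $P_d$ spanned by any ball in the $1$--skeleton of $X$ is contractible; see the proof of \cite[III.$\Gamma$.3.23]{BH}. If $r_0$ is large in terms of $d$, $C$ and $n$, the previous paragraph lets us extend the identity of $X\subset P_d$, one skeleton at a time, to a retraction $P_d^{(n+1)}\to X$ that moves points a bounded distance. Contracting a ball of $X$ in $P_d^{(n+1)}$ and applying this retraction proves (U3).
\end{proof}

\begin{cor}\label{dichotomy}\DichotomyCor\end{cor}

\begin{proof}
Part (2) follows from Proposition \ref{small} and Theorem \ref{splice}.

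For part (1), first let $n\geq4$. Models of bounded distortion have bounded mesh, because $\cP$ is finite. Their universal covers are uniformly bi-Lipschitz to $\HH^n$. This gives (U2) and (U3), and comparing the volumes of small balls about vertices gives (U1). So by Theorem \ref{splice} such models cannot come from a Lego set.

Now let $n\leq3$. Let $\cC$ be a compact neighborhood of the set in Theorem \ref{thick}, and take $\epsilon_0$ from Proposition \ref{small}. Round the edge lengths of the triangulations of Theorem \ref{thick} to multiples of a small constant. This leaves a finite set $\cP\subset\cC$ of simplices and gives $(\cP,\epsilon_0)$--models of bounded distortion. By Proposition \ref{small}, every closed $(\cP,\epsilon_0)$--manifold is aspherical and has word-hyperbolic fundamental group. It is therefore hyperbolic, by the classification of surfaces or by geometrization \cite{MT}. For a non-orientable $3$--manifold, apply geometrization to the orientation cover and then use Mostow rigidity and \cite{GMT}.
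\end{proof}

\end{document}
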